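\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\no}[1]{{:}#1{:}}

\title[The vertex algebra of an algebraic surface]{Hecke modifications along curves and the vertex algebra of an algebraic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

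\begin{abstract}
Vafa--Witten asked why conformal field theory appears in the topology of instanton moduli spaces. Feigin--Gukov predicted that, for a complex surface, the relevant vertex algebra is generated by Hecke modifications along curves. For every smooth projective surface $S$ with $b_1=0$ and every rank $r$, we prove that Hecke modifications along smooth curves of arbitrary genus and self-intersection define mutually local fields, and we compute the vertex algebra they generate. It extends to a conformal vertex algebra with the predicted central charge $r\chi(S)+(r^3-r)K_S^2$. The curves orthogonal to a nef polarization act on the tautological homology of the moduli spaces of stable sheaves. A $(-1)$-curve gives $r$ free fermions with the Urod central charge, and a fibre of genus $g$ gives a Coulomb branch.

The key ingredient is a Vafa--Intriligator formula for families of coherent sheaves on a curve, which expresses a Hecke correspondence through lattice vertex operators on a spectral cover.
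\end{abstract}
\maketitle

\section{Introduction}

Vafa--Witten \cite{VW} observed that generating series of Euler characteristics of instanton moduli spaces behave like characters of a two-dimensional conformal field theory. In higher rank there are two main geometric explanations of this phenomenon involving curves. Nakajima \cite{Na1} obtained affine Lie algebras from configurations of $(-2)$-curves. Jiang--Li--Zhao \cite{JLZ} recently obtained the basic representation of $\widehat{\mathrm{gl}}_r$ from the exceptional curve of a blow-up. In this paper we give one construction which applies to all smooth curves on a surface simultaneously.

\subsection{The vertex algebra of a four-manifold}
Feigin--Gukov \cite[\S1]{FG} proposed that a four-manifold $M$ determines a vertex algebra $\mathrm{VOA}[M]$ acting on the cohomology of its instanton moduli spaces. For a complex surface, it should be generated by Hecke modifications
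\begin{equation}\label{eq:hecke}
0\to E'\to E\to \iota_*F\to 0
\end{equation}
along curves $\iota\colon C\hookrightarrow S$. For $\mathrm{SU}(2)$ its central charge should be $13\chi+18\sigma$. A blow-up should contribute the Urod algebra of \cite{BFL}, of central charge $-5$.

In rank one this is the lattice vertex algebra of Grojnowski \cite{Gr} and Nakajima \cite[Ch.~9]{Na2}. In higher rank, for general curves, it was not known that the operators \eqref{eq:hecke} generate a vertex algebra at all.

\subsection{The main results}
Let $S$ be a smooth connected complex projective surface with $b_1(S)=0$ and canonical class $K$, and fix $r\ge1$. Curves are smooth and connected. Let $\mb V$ be the graded dual of the algebra of descendents, summed over all Chern characters of rank $r$ (\S\ref{sec:fock}). The homology of every family of torsion-free sheaves maps to $\mb V$.

For a curve $C$ and $0\le k\le r$, let $Q_k(z)$ be the generating series, graded by $\chi(F)$, of the modifications \eqref{eq:hecke} in which $F$ has rank $k$ on $C$. The \textbf{Hecke series} are
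\[
\Phi^+_{C,k}(z)=Q_0(z)^{-1}Q_k(z),\qquad \Phi^-_{C,k}(z)=Q_{r-k}(z)\,Q_r(z)^{-1}.
\]
Inserting characteristic classes of $F$ gives series $\Phi^\pm_{C,k}[f](z)$, indexed by symmetric polynomials $f$ in $k$ variables (Definition \ref{def:hecke}).

On the algebraic side, let $\Lambda=\mathrm{Num}(S)$ with the form $(\alpha,\beta)=-\alpha\cdot\beta$, and let $\mathsf V_\Lambda$ be the lattice vertex superalgebra. Regard the differential algebra $\mc P_r=\mb C[\partial^np_i,(p_i-p_j)^{-1}]$, with $1\le i\ne j\le r$ and $n\ge0$, as a commutative vertex algebra. The symmetric group $\mathfrak S_r$ acts on
\[
\mc A=\mc P_r\otimes \mathsf V_\Lambda^{\otimes r}.
\]
For $I=\{i_1<\dots<i_k\}$ put $\delta_I=\prod_{a<b}(p_{i_a}-p_{i_b})$ and $e_I^\alpha=e^\alpha_{i_1}\cdots e^\alpha_{i_k}$. Define $\mathfrak S_r$-invariant elements
\begin{equation}\label{eq:phi}
\begin{aligned}
\varphi^+_{C,k}[f]&=\sum_{|I|=k}f(p_I)\,\delta_I^{-K\cdot C}\,e_I^{C},\\
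\varphi^-_{C,k}[f]&=\sum_{|I|=k}f(p_I)\,\delta_I^{-K\cdot C}\prod_{i\in I}\prod_{j\ne i}(p_i-p_j)^{K\cdot C}\,e_I^{-C}.
\end{aligned}
\end{equation}
For a set $\mc C$ of curves, let $\mc V(\mc C)\subset\mc A^{\mathfrak S_r}$ be the vertex subalgebra generated by the elements \eqref{eq:phi} with $C\in\mc C$.

\begin{theorem}\label{thm:A}
The space $\mb V$ is a faithful $\mc A^{\mathfrak S_r}$-module. For every curve $C$, every $1\le k\le r$ and every homogeneous $f$, the series $\Phi^\pm_{C,k}[f](z)$ is the field of $\varphi^\pm_{C,k}[f]$, up to a power of $z$, a constant sign and the usual lattice cocycle.

In particular, the normalized Hecke series of any set $\mc C$ of curves are mutually local, and the vertex superalgebra they generate is $\mc V(\mc C)$.
\end{theorem}

No condition is imposed on the genera, the self-intersections or the mutual position of the curves.

Modifications at points give Heisenberg fields $a(\gamma)(z)$ for $\gamma\in H^*(S)$, and a Virasoro field $L(z)$ (\S\ref{sec:conf}). To state their relation with the curves, let $H$ be a nef divisor and let $c\in\Lambda$ satisfy $\gcd(r,c\cdot H)=1$. Let $M(c,n)$ be the moduli space of $\mu_H$-stable sheaves with Chern character $(r,c,n)$. It is the Gieseker moduli space for a small ample perturbation of $H$, and it is projective and fine; see \cite[\S\S4.6, 4.C, 5.3]{HL}. Let $R^*(M(c,n))\subset H^*(M(c,n))$ be the subring generated by the K\"unneth components of $\ch(\mc U)\exp(-c_1(\mc U|_x)/r)$, where $\mc U$ is a universal sheaf and $x\in S$.

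\begin{theorem}\label{thm:B}
Let $\mc C$ be a set of curves on $S$.
\begin{enumerate}
\item The fields of $\mc V(\mc C)$, the fields $a(\gamma)(z)$ and $L(z)$ generate a conformal vertex superalgebra $\widehat{\mc V}(\mc C)$, with conformal vector $L$ and central charge
\[
r\chi(S)+(r^3-r)K^2 .
\]
The element $\varphi^\pm_{C,k}[f]$ is primary of weight $\deg f-\frac k2C^2+\frac{k(r-k)}2K\cdot C$.
\item If $H\cdot C=0$ for all $C\in\mc C$, then $\widehat{\mc V}(\mc C)$ acts on
\[
\mathbf H=\bigoplus_{c'\in c+\mb Z\mc C}\ \bigoplus_n R^*(M(c',n))^\vee .
\]
If $K\cdot H<0$, or if $S$ is a K3 surface, then $\mathbf H$ is the full homology of these moduli spaces.
\end{enumerate}
\end{theorem}

Here $\chi(S)$ is the topological Euler number. For $r=2$, subtracting the contribution $\chi(S)$ of the Heisenberg algebra leaves $\chi+6K^2=13\chi+18\sigma$, as predicted. Part (2) applies to the smooth exceptional curves of a resolution of a normal projective surface, and to the smooth components of the fibres of a fibration.

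\begin{corollary}\label{cor:C}
\begin{enumerate}
\item Let $C$ be a $(-1)$-curve. Then $\mc V(\{C\})$ contains $r$ pairs of free fermions $\psi_j,\psi_j^*$, $0\le j<r$, which are primary of weights $j+1-\frac r2$ and $\frac r2-j$. The vector $L$ is the sum of two commuting Virasoro vectors. One belongs to the fermions and has central charge $r-(r^3-r)$. The other has the central charge attached to the blown-down surface. If $C\in\mc C$, the module $\mathbf H$ is the tensor product of the fermionic Fock space with a multiplicity space.
\item If $\mc C$ is an ADE configuration of $(-2)$-curves, the elements $\varphi^\pm_{C,1}[1]$ generate the corresponding affine vertex algebra at level $r$.
\item If $C^2=0$ and $C$ has genus $g$, then $\mc V(\{C\})$ is commutative. As a differential algebra it is generated by the coordinate ring of the Coulomb branch of $(\mathrm{GL}_r,\mathfrak{gl}_r^{\oplus g})$.
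\end{enumerate}
\end{corollary}

Part (1) identifies the geometric conformal vector of a blow-up, a question left open in the introduction of \cite{JLZ}. It is the Sugawara vector of $\widehat{\mathrm{gl}}_r$ shifted by the derivative of the Weyl vector. For $r=2$ its $\mathrm{sl}_2$ part has central charge $-5$, and it is the value at $\epsilon=0$ of the family of Urod vectors in \cite[\S2.2]{BFL}.

\subsection{Main difficulties and outline of the proof}
Surjections onto line bundles on $C$ do not form a proper correspondence, so we must allow $F$ to have torsion. The resulting series $Q_k(z)$ are not local, already in rank one. Moreover, a general pair $(S,C)$ has neither a torus action nor a quiver description. We proceed in three steps.

\medskip\noindent\textbf{Step 1. A Vafa--Intriligator formula in families.}
We compute $Q_k(z)$ on all descendents, also when $E|_C$ has torsion. The answer is a sum over $k$-element subsets of the $r$ roots $u_i(z)$ of an equation $Z(u)=z$, whose coefficients are commuting operators on $\mb V$.

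\medskip\noindent\textbf{Step 2. The spectral cover.}
The summands are lattice vertex operators evaluated at the roots $u_i(z)$, times a common non-local factor. Division by $Q_0$ or $Q_r$ removes this factor. Locality in $z$ then follows from locality in $u$.

\medskip\noindent\textbf{Step 3. Modifications at points.}
These act on the equation $Z(u)=z$ by derivations. The canonical class contributes non-local terms to their commutators with the vertex operators. The terms cancel against the variation of a factor produced in Step 2.

\subsection{Relation to previous work}
Modifications at points were studied by Baranovsky \cite{Bar}, Lehn \cite{Le}, Schiffmann--Vasserot \cite{SV}, Maulik--Okounkov \cite{MO} and Negu\c{t} \cite{Ne}. Mellit--Minets--Schiffmann--Vasserot \cite{MMSV} described their action on tautological classes for general surfaces. The Virasoro algebra and its central charge are due to them \cite[Theorem~A]{MMSV}. What is new in Theorem \ref{thm:B} is its relation with the curves. Butson--Rap\v{c}\'ak \cite{BR} pointed out that Negu\c{t}'s algebras lack the operators along curves. Butson \cite{Bu} conjectured a description of these operators in the equivariant toric setting and proved it in rank one. Our setting is non-equivariant, and we make no claim about his conjecture.

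Corollary \ref{cor:C}(2) is the action found by Nakajima \cite{Na1,Na3} on ALE spaces and K3 surfaces. Cohomological Hall algebras of modifications along curves, and their relation with Yangians for such configurations, are studied in \cite{DPSSV}. The fermions of \cite{JLZ} come from semiorthogonal decompositions and a stable limit, and Jiang--Zong \cite{JZ} realized the finite Clifford relations there by flag correspondences. Those results cover Grothendieck groups and integral coefficients, which we do not treat. Urod algebras of higher rank were constructed algebraically in \cite{ACF}.

Our localization computation follows the method of Marian--Oprea \cite{MaO}. The vertex operators in the variable $u$ are of the kind occurring in Joyce's vertex algebra \cite{Jo}. The substitution $u=u_i(z)$ is an operator-valued form of the construction of permutation-twisted modules \cite{BDM}. Free fields on a spectral curve are a familiar idea in physics; see for example \cite{DHSV}.

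We do not prove all of the proposal in \cite{FG}. We do not treat non-tautological classes or $b_1>0$, we do not adjoin the higher spin currents attached to points, and we do not identify characters with Vafa--Witten partition functions.

\subsection{Organization and notation}
In \S\ref{sec:fock} we define the operators. The three steps occupy \S\ref{sec:VI}, \S\ref{sec:lattice} and \S\ref{sec:conf}. In \S\ref{sec:main} we prove the main results.

(Co)homology has complex coefficients. In \S\S\ref{sec:fock}--\ref{sec:conf}, a prime or $\partial$ applied to a series in $u$ means $d/du$, and $\theta=z\,d/dz$. For such a series $f$, we write $\Res f$ for the coefficient of $u^{-1}$. We write $f_+$ and $f_-$ for the parts of $f$ with non-negative and with negative exponents.

\section{Hecke correspondences and the descendent Fock space}\label{sec:fock}

\subsection{The Fock space}
A \textbf{family} is a flat family $E$ of rank $r$ torsion-free sheaves on $S$ over a projective scheme $B$. Its descendents are the classes $\ch_m(\gamma)=\int_S\gamma\,\ch_m(E)\in H^*(B)$. Let $t_m$, $m\ge1$, be generic elements of $H^*(S)$, and write
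\[
t(u)=\sum_{m\ge1}t_m\frac{u^m}{m!}=t^0(u)+t^{\dv}(u)+t^{\pt}(u)[\pt],\qquad
\langle t,E\rangle=\sum_m\int_St_m\,\ch_m(E),
\]
with $t^{\dv}\in H^2(S)$. Give $t^0_m$, $t^{\dv}_m$, $t_m^{\pt}$ the weights $m-2$, $m-1$, $m$, and let $\mb C[t]$ be the polynomial ring in the variables of positive weight. Put $q=e^{t^0_2}$ and
\[
\mb V=\bigoplus_{c\in\Lambda,\ n\in\mb Q}\mb V_{c,n},\qquad \mb V_{c,n}=e^{c\cdot t_1^{\dv}}q^n\,\mb C[t].
\]
The parity of $\mb V_{c,n}$ is that of $c^2$. A family with Chern character $(r,c,n)$ and a class $\mathfrak z\in H_*(B)$ define the vector
\[
\tau(E,\mathfrak z)=\int_{\mathfrak z}\exp\langle t,E\rangle\in\mb V_{c,n}.
\]
Cap product with $\ch_m(\gamma)$ becomes the derivative with respect to $t_m$ in the direction $\gamma$. A series in $t$ and the descendents is called the \textbf{symbol} of the operator obtained by placing all derivatives on the right. Colons refer to this ordering.

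\subsection{The Hecke series}
Let $C$ be a curve of genus $g$, and fix $x\in C$. The restriction $V=E|_C$ is a flat family of coherent sheaves on $C$, of rank $r$ and degree $e=c\cdot C$. Let $\pi\colon\Quot_{k,d}\to B$ parametrize the quotients $V\to F$ with $\mathrm{rk}\,F=k$ and $\chi(F)=d$. It carries the family $E'$ of \eqref{eq:hecke}.

Let $\mathrm{Coh}$ be the stack of sheaves of rank $r$ and degree $e$ on $C$. The map $\pi$ is a base change of the universal Quot scheme over $\mathrm{Coh}$, which is a projective morphism of smooth stacks. Hence there is a Gysin map $\pi^!$, of relative dimension
\begin{equation}\label{eq:dim}
rd-ke-k^2(1-g).
\end{equation}
For formal variables $b_j$, put $b(u)=\sum_{j\ge1}b_ju^j$ and $b(F)=\sum_j j!\,b_j\,\ch_j(F|_x)$. Define
\[
Q_k(z)\,\tau(E,\mathfrak z)=\sum_d\big((-1)^{k-1}z\big)^d\ \tau\big(E',\,e^{b(F)}\cap\pi^!\mathfrak z\big).
\]

This extends canonically to $\mb V$. By Heinloth \cite{He}, the ring $H^*(\mathrm{Coh})$ is freely generated by $\ch_m(V|_x)$ for $m\ge1$, by $\int_C\ch_m(V)$ for $m\ge2$, and by the K\"unneth components of the $\ch_m(V)$ along $H^1(C)$. For $V=E|_C$ the first two kinds are $\ch_m(\pt)$ and $\ch_m(C)$, and the odd generators vanish because $H^1(S)=0$. The symbol of $Q_k$ is therefore the generating series of the push-forwards of $\exp(b(F)-\langle t,\iota_*F\rangle)$ to $\mathrm{Coh}$, taken modulo the odd generators.

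We have $Q_0=1+O(z)$. The top coefficient of $Q_r$, where $F=V$, is the invertible operator $E\mapsto E(-C)$ times $\pm e^{b(V)}$. By \eqref{eq:dim}, all other coefficients of $Q_r$ lower the weight. Hence $Q_r(z)$ is an automorphism of $\mb V[z^{\pm1}][[b]]$.

\begin{definition}\label{def:hecke}
Put $\Phi^+_{C,k}=Q_0^{-1}Q_k$ and $\Phi^-_{C,k}=Q_{r-k}Q_r^{-1}$. If $f$ is the product of the power sums of degrees $j_1,\dots,j_l$, let $\Phi^\pm_{C,k}[f]$ be the value of $\prod_a(\pm\partial/\partial b_{j_a})\Phi^\pm_{C,k}$ at $b=0$. We extend this linearly in $f$, which Proposition \ref{prop:hecke} shows to be consistent.
\end{definition}

\subsection{Vertex operators in the spectral variable}
For $\gamma\in H^*(S)$ and $\alpha\in H^2(S)$, put
\begin{gather*}
D_\gamma(u)=-\sum_{m\ge1}(m-1)!\,\ch_m(\gamma)u^{-m},\qquad Y=u^re^{D_{\pt}},\qquad T=\partial^2t^0,\qquad Z=Ye^{T},\\
s_\alpha=\alpha\cdot\partial t^{\dv}+\tfrac12(K\cdot\alpha)\,T,\qquad J_\alpha=-D_\alpha-s_\alpha'.
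\end{gather*}
For $\alpha\in\Lambda$, let $\Gamma_\alpha(u)$ be the operator with symbol
\[
\Gamma_\alpha(u)=e^{-s_\alpha(u)}\,u^{\ch_1(\alpha)}\exp\Big(-\sum_{m\ge2}(m-2)!\,\ch_m(\alpha)u^{1-m}\Big).
\]
As symbols, $\partial\log\Gamma_\alpha=J_\alpha$. The following two rules are immediate. In both, the variable of the left-hand operator is the larger one.
\begin{itemize}
\item[(R1)] Moving the derivatives in $\Gamma_\alpha(v)$ to the right replaces $\partial t^{\dv}(u)$ by $\partial t^{\dv}(u)+\alpha\log(v-u)$.
\item[(R2)] For $\gamma\in H^2(S)$, moving $D_\gamma(u)$ to the right of $e^{-s_\alpha(v)}$ replaces it by $D_\gamma(u)+\gamma\cdot\alpha/(u-v)$.
\end{itemize}
They give the usual relations
\begin{equation}\label{eq:ope}
\begin{gathered}
\Gamma_\alpha(u)\Gamma_\beta(v)=(u-v)^{(\alpha,\beta)}\no{\Gamma_\alpha(u)\Gamma_\beta(v)},\\
J_\alpha(u)\Gamma_\beta(v)\sim\frac{(\alpha,\beta)}{u-v}\Gamma_\beta(v),\qquad
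J_\alpha(u)J_\beta(v)\sim\frac{(\alpha,\beta)}{(u-v)^2}.
\end{gathered}
\end{equation}

\section{The Vafa--Intriligator formula in families}\label{sec:VI}

Let $\mb V^{\le N}\subset\mb V$ consist of the vectors of weight at most $N$ in the variables $t_m^{\pt}$. The operators $q^n$, $t^0_m$ ($m\ge3$) and $\ch_m(\pt)$ generate a commutative algebra $R_N$ of operators on $\mb V^{\le N}$, in which the $\ch_m(\pt)$ generate a nilpotent ideal. The operators $Q_k$, $\Gamma_\alpha$ and $J_\alpha$ preserve $\mb V^{\le N}$ and are $R_N$-linear. All constructions below are compatible with increasing $N$, so we write $R$ for $R_N$.

Modulo nilpotents, $Z(u)^{1/r}\in R((u))$ has the form $q^{1/r}u+O(u^2)$. It therefore has a compositional inverse $u(y)\in R((y))$. Put $z=y^r$ and $\zeta=e^{2\pi\sqrt{-1}/r}$. The series
\[
u_i(z)=u(\zeta^iy),\qquad 1\le i\le r,
\]
solve $Z(u)=z$, and they can be substituted into any Laurent series in $u$. Put
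\begin{gather*}
P(u)=\prod_i(u-u_i),\qquad \Delta_I=\prod_{i\ne j\in I}(u_i-u_j),\qquad \ell=-\sum_{n\ge1}\frac{z^n}{nZ^n},\\
\kappa=\exp\ell_+,\qquad \nu=Y^{-1}\exp\Big(-\sum_{n\ge1}\frac{(Z^n)_-}{nz^n}\Big).
\end{gather*}
Then $\kappa\in R[[u,z]]$ and $\nu\in R[u^{-1},z^{-1}]$. We write $\kappa_i,\nu_i$ for their values at $u=u_i$.

\begin{theorem}\label{thm:VI}
Put $G=\Gamma_Ce^b$. The symbol of $Q_k(z)$ is
\begin{equation}\label{eq:VI}
\exp\Res\Big(\ell\,\partial\log(G\kappa^{1-g})\Big)\cdot
\sum_{|I|=k}\Delta_I^{1-g}\prod_{i\in I}G(u_i)\,(\theta u_i)^{1-g}\,\kappa_i^{2-2g}.
\end{equation}
Moreover, for every power series $f(u)$,
\begin{equation}\label{eq:WH}
1-z/Z=\kappa\nu P,\qquad -\Res(\ell f')-\sum_if(u_i)=\Res(f\,\partial\log\nu).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Test families.} Choose large integers $m\equiv1$ and $N\equiv e\pmod r$, and put $d_0=(e-mN)/r$. Let $W=\bigoplus_{a=1}^{r+m}W_a$ be a sum of copies of a line bundle of degree $d_0$ on $C$. Let $U$ be a sum of $m$ copies of a line bundle of degree $d_0-N$. A torus scales the summands with independent weights $w_a$ and $v_j$.

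Let $B\subset\mathrm{Hom}(U,W)$ be the set of injective maps, with the family $V=W/U$. Evaluation at $N-2g+1$ distinct points of $C$ is surjective, so the complement of $B$ has codimension at least $N-2g+1$. Hence the equivariant cohomology of $B$ is $\mb C[w,v]$ in a range of degrees growing with $N$. With $Y_W=\prod_a(u-w_a)$ and $Y_U=\prod_j(u-v_j)$, this family has
\[
Y=Y_W/Y_U,\qquad G=e^{b-s_C}\,Y^{d_0}Y_U^N .
\]
Its odd generators vanish. Its even generators of degree at most $m$ are algebraically independent, since they span the power sums in $w$ and in $v$. It suffices to verify the theorem on these families, in each fixed degree, for $m\gg0$ and then $N\gg0$. We may also specialize $t$ and $b$ to polynomials in $u$ with complex coefficients.

\emph{Localization.} For $N>2g-2$, the scheme $\Quot(V)\subset B\times\Quot(W)$ is the zero locus of a section of the vector bundle $\mathrm{Hom}(U,F)$. The obstruction theories are compatible, by the sequence
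\[
0\to U\to\ker(W\to F)\to\ker(V\to F)\to0 .
\]
We may therefore apply virtual localization \cite{GP} on $\Quot(W)$, with total tangent class $\RHom(V,F)-\RHom(F,F)$.

At a fixed point, $F=\bigoplus F_a$. Here $F_a=W_a$ for $a$ in a $k$-element set $I$, and $F_a=W_a/W_a(-\mc D_a)$ with $\mc D_a\in\mathrm{Sym}^{d_a}C$ for $a\notin I$. The fixed part of the tangent class is the tangent bundle of $\prod_{a\notin I}\mathrm{Sym}^{d_a}C$.

Let $\mc L$ be a family of line bundles on $C$ with Euler characteristic $\chi$ and $c_1(\mc L|_x)=u$. Let $-2\Theta$ be the integral over $C$ of the square of the $H^1(C)$-component of $c_1(\mc L)$. Grothendieck--Riemann--Roch gives $\langle t,\iota_*\mc L\rangle=s_C(u)+\chi T(u)-\Theta T'(u)$, and
\begin{equation}\label{eq:line}
\frac{\exp(b(\mc L)-\langle t,\iota_*\mc L\rangle)}{\mathrm{eu}(\RHom(V,\mc L))}=G(u)\,Z(u)^{-\chi}\exp\big(\Theta Z'(u)/Z(u)\big).
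\end{equation}
Write $Z=(u-w_a)Z_a$ and $G=(u-w_a)^{d_0}G_a$. Removing the fixed part from the contribution of $F_a$ replaces $Z,G$ by $Z_a,G_a$ in \eqref{eq:line}.

By Serre duality, a pair $a<a'$ contributes
\[
(-1)^{\chi(F_a,F_{a'})}\,\mathrm{eu}\big((F_a^\vee\otimes F_{a'})|_x\big)^{2-2g}.
\]
The product of these signs is $(-1)^{k\sum d_a+(1-g)\binom k2}$. Together with the sign in the definition of $Q_k$, this weights $d_a$ by $(-z)^{d_a}$. An index $a\in I$ contributes
\[
\mathsf B_a=\big(z/Z'(w_a)\big)^{d_0+1-g}G_a(w_a).
\]
For $a\notin I$ we have $c_1(W_a(-\mc D_a)|_x)=w_a-\eta$, where $\eta$ is the usual divisor class on the symmetric product. We use the standard formula
\[
\int_{\mathrm{Sym}^dC}f_1(\eta)e^{\Theta f_2(\eta)}=[\eta^d]\,f_1(\eta)\big(1+\eta f_2(\eta)\big)^g
\]
and sum over $d_a$ by Lagrange inversion. This replaces $w_a-\eta$, also in the pair factors, by the root $x_a(z)$ of $Z=z$ near $w_a$. The contribution of $a$ becomes
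\[
\mathsf B_a\,G(x_a)^{-1}\Big((x_a-w_a)^2\,\frac{Z'(x_a)}{Z(x_a)}\Big)^{g-1}.
\]
The Euler class in the pair factor is, up to sign,
\[
\frac{(w_a-w_{a'})(x_a-x_{a'})}{(w_a-x_{a'})(x_a-w_{a'})},\qquad \frac{w_a-w_{a'}}{w_a-x_{a'}},\qquad w_a-w_{a'},
\]
according as neither index, only $a$, or both indices lie in $I$.

\emph{Simplification.} Fix a disc $|u|\le\rho$. Choose $z_0>0$ such that $|Z|>z_0$ on its boundary for all small $w,v$. For $|z|\le z_0$ the $x_a$ are all the roots of $Z=z$ in the disc. With $P_W=\prod_a(u-x_a)$, we get
\begin{equation}\label{eq:fact}
1-z/Z=\kappa\,P_W/Y_W,
\end{equation}
because $\log(P_W/Y_W)$ contains only negative powers of $u$. Evaluating at the poles, zeros and roots gives
\begin{equation}\label{eq:values}
\kappa(v_j)=\frac{Y_W(v_j)}{P_W(v_j)},\quad
\kappa(w_a)=\frac{-z\,Y_W'(w_a)}{Z'(w_a)P_W(w_a)},\quad
\frac{Z'(x_a)}{Z(x_a)}=\frac{\kappa(x_a)P_W'(x_a)}{Y_W(x_a)}.
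\end{equation}
By \eqref{eq:values}, the term with $I=\emptyset$ equals
\[
\prod_j\kappa(v_j)^N\prod_ae^{f(w_a)-f(x_a)},\qquad f=b-s_C-d_0T+(1-g)\log\kappa .
\]
By \eqref{eq:fact}, we have $\Res(\ell f')=\sum_a(f(w_a)-f(x_a))$ and $\Res(\ell/(u-v_j))=\log\kappa(v_j)$. Also $\Res(\ell Z'/Z)=0$, so $-\Res(\ell T')=\Res(\ell Y'/Y)$. Hence this term is the exponential factor in \eqref{eq:VI}.

The ratio of the term for $I$ to the term for $\emptyset$ is
\[
\prod_{i\ne j\in I}(x_i-x_j)^{1-g}\prod_{i\in I}G(x_i)\Big(\frac{Z'(x_i)}{Z(x_i)}\Big)^{1-g}\Big(\frac{Y_W(x_i)}{P_W'(x_i)}\Big)^{2-2g}.
\]
We have $\theta x_i=Z(x_i)/Z'(x_i)$. By \eqref{eq:values}, the ratio is the summand of \eqref{eq:VI} with $x_i$ in place of $u_i$. This proves \eqref{eq:VI} near $z=0$, except that $I$ runs over the subsets of all $r+m$ roots.

\emph{The small roots.} The summand for $I$ is $\prod_{i\in I,\,a\notin I}(x_i-x_a)^{g-1}$ times a function which is regular for $z\ne0$. Its poles are at most simple, and they cancel in the sum by symmetry. So the sum is holomorphic for $0<|z|\le z_0$, and we can extract its coefficients on the circle $|z|=z_0$.

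Take $z_0$ small and $w,v$ generic. Replace $(w,v)$ by $(\lambda w,\lambda v)$ and let $\lambda\to0$. Then $r$ of the roots converge to the simple roots of $u^re^T=z$, and their Taylor series in $\lambda$ are the $u_i(z)$. Each of the other $m$ roots differs from some $\lambda v_j$ by a quantity of exact order $\lambda^{r+1}$. At such a small root, $Y=ze^{-T}$ is of order one, so $G=O(\lambda^N)$. The other factors of a summand have poles in $\lambda$ of order bounded independently of $N$. Hence the subsets containing a small root do not contribute in any fixed degree once $N\gg0$. This proves \eqref{eq:VI}.

Finally write $P_W=PP_0$, where $P_0$ collects the small roots. On a circle separating the small roots from the others, with $|Z|<|z|$, equation \eqref{eq:fact} reads
\[
1-Z/z=(-e^T\kappa P/z)\cdot(P_0/Y_U).
\]
The first factor is invertible inside the circle. The second is invertible outside it and equals $1$ at infinity. Thus $\nu=P_0/Y_W$. Both identities \eqref{eq:WH} now follow from \eqref{eq:fact} and the formula for $\Res(\ell f')$.
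\end{proof}

\section{The spectral cover and the lattice vertex algebra}\label{sec:lattice}

\subsection{The twisted module}
Fix a bimultiplicative map $\varepsilon\colon\Lambda\times\Lambda\to\{\pm1\}$ with $\varepsilon(\alpha,\beta)\varepsilon(\beta,\alpha)=(-1)^{\alpha\cdot\beta+\alpha^2\beta^2}$. Let $\varepsilon_\alpha$ act on $\mb V_{c,n}$ by $\varepsilon(\alpha,c)$. Put $h(\alpha)=-\frac12(\alpha^2+K\cdot\alpha)\in\mb Z$, and define
\begin{equation}\label{eq:X}
p_i(z)=\frac{u_i(z)}z,\qquad
X_i^\alpha(z)=\Gamma_\alpha(u_i)\,\varepsilon_\alpha\,(\partial_zu_i)^{h(\alpha)}\,\kappa_i^{-K\cdot\alpha}.
\end{equation}
These are twisted fields, that is, maps $\mb V\to\mb V((y))$. If twisted fields satisfy $(z_1-z)^N[A(z_1),B(z)]=0$, their products are defined by
\[
\sum_n(A_{(n)}B)(z)\,x^{-n-1}=x^{-N}\big((z_1-z)^NA(z_1)B(z)\big)\big|_{z_1=z+x}.
\]
Mutually local twisted fields generate a vertex superalgebra under these products \cite{Li,Bak}.

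\begin{proposition}\label{prop:twisted}
The fields \eqref{eq:X} are mutually local. The assignment $p_i\mapsto p_i(z)$, $e_i^\alpha\mapsto X_i^\alpha(z)$ extends to an injective homomorphism from $\mc A$ to a vertex superalgebra of twisted fields. It makes $\mb V$ a faithful $\mc A^{\mathfrak S_r}$-module.
\end{proposition}

\begin{proof}
For $\alpha\in\Lambda$ put
\[
J_i^\alpha(z)=J_\alpha(u_i)\,\partial_zu_i-(K\cdot\alpha)\,\partial_z\big(\tfrac12\log\partial_zu_i+\log\kappa_i\big).
\]
The quotient $(u(y_1)-u(y_2))/(y_1-y_2)$ is a unit of $R[[y_1,y_2]][y_1^{-1},y_2^{-1}]$, since it is a unit modulo nilpotents. Thus $u_i(z_1)-u_j(z_2)$ is a unit times $\zeta^iy_1-\zeta^jy_2$, which divides $z_1-z_2$. By \eqref{eq:ope}, the fields $X_i^\alpha$ and $J_i^\alpha$ are mutually local. For $i\ne j$ this factor is invertible at $y_1=y_2$, so fields with different indices have no singular products. The fields $p_i$ and $(p_i-p_j)^{-1}$ have coefficients in $R$ and are central.

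Fix $i$ and omit it. By \eqref{eq:ope} and the identity $h(\alpha+\beta)=h(\alpha)+h(\beta)+(\alpha,\beta)$, we have
\[
X^\alpha_{(n)}X^\beta=0\quad(n\ge-(\alpha,\beta)),\qquad X^\alpha_{(-(\alpha,\beta)-1)}X^\beta=\varepsilon(\alpha,\beta)X^{\alpha+\beta}.
\]
The $J^\alpha$ satisfy the Heisenberg relations. From the expansion
\[
\frac{\partial_{z_1}u(z_1)}{u(z_1)-u(z)}=\frac1{z_1-z}+\frac12\partial_z\log\partial_zu+O(z_1-z)
\]
we get $J^\alpha_{(n)}X^\beta=\delta_{n,0}(\alpha,\beta)X^\beta$ for $n\ge0$, and $J^\alpha_{(-1)}X^\alpha=\partial_zX^\alpha$. Together with $X^0=1$, these relations characterize $\mathsf V_\Lambda$; see \cite[\S5.4]{Kac}. This gives the homomorphism. The substitution $y\mapsto\zeta y$ permutes the indices cyclically, so invariant elements give fields with integral powers of $z$.

Since $\mathsf V_\Lambda^{\otimes r}$ is simple, a non-zero kernel would meet $\mc P_r$. On $\mb V^{\le0}$ we have $Z=u^re^T$. By specializing $T$, we can make $u(y)$ any polynomial with a simple zero at $0$. Such polynomials have arbitrary jets at the $r$-th roots of unity. Hence the $p_i(z)$ satisfy no polynomial differential equation, and the kernel is zero.
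\end{proof}

\subsection{The Hecke series as vertex operators}

\begin{proposition}\label{prop:hecke}
We have
\begin{align*}
\Phi^+_{C,k}&=\sum_{|I|=k}\Delta_I^{1-g}\,\no{\prod_{i\in I}\Gamma_C(u_i)\,e^{b(u_i)}(\theta u_i)^{h(C)}\kappa_i^{-K\cdot C}},\\
\Phi^-_{C,k}&=\pm\sum_{|I|=k}\Delta_I^{1-g}\,\no{\prod_{i\in I}\Gamma_{-C}(u_i)\,e^{-b(u_i)}(\theta u_i)^{h(-C)}\kappa_i^{K\cdot C}P'(u_i)^{K\cdot C}},
\end{align*}
where the sign is $(-1)^{k(r-k)(g-1)}$.
\end{proposition}

\begin{proof}
Call the right-hand sides $\Psi^\pm$. By adjunction, $2g-2=C^2+K\cdot C$. Hence $h(C)=1-g$ and $h(-C)=g-1-C^2$.

The symbol of $Q_0$ depends on the $\ch_m(C)$ only through the factor $\exp(-\Res(D_C\log\kappa))$. By (R2), the symbol of $Q_0\Psi^+$ is the product of the two symbols, with an extra factor $\prod_{i\in I}\kappa_i^{-C^2}$ in the term $I$. This is \eqref{eq:VI}, so $Q_0\Psi^+=Q_k$.

By \eqref{eq:WH}, the symbol of $Q_r$ depends on $t^{\dv}$ only through the factor $\exp\Res(s_C\,\partial\log\nu)$. By (R1), the symbol of $\Psi^-Q_r$ is the product of the two symbols, with an extra factor $\prod_{i\in I}\nu_i^{-C^2}$ in the term $I$. Differentiating the first identity in \eqref{eq:WH} at $u_i$ gives $\nu_i^{-1}=(\theta u_i)\,\kappa_iP'(u_i)$. So this term is the symbol of $Q_r$ times
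\[
\pm\Delta_I^{1-g}\prod_{i\in I}G(u_i)^{-1}(\theta u_i)^{g-1}\kappa_i^{2g-2}P'(u_i)^{2g-2}.
\]
Since
\[
\Delta_{\{1,\dots,r\}}\,\Delta_I=(-1)^{k(r-k)}\Delta_{I^c}\prod_{i\in I}P'(u_i)^2,
\]
it is the term $I^c$ of \eqref{eq:VI} for $Q_{r-k}$. Thus $\Psi^-Q_r=Q_{r-k}$.
\end{proof}

\section{Modifications at points and the conformal vector}\label{sec:conf}

\subsection{The Heisenberg and Virasoro operators}
Let $\epsilon_1,\epsilon_2$ be the Chern roots of $T_S$. Define two $H^*(S)$-valued series
\begin{gather*}
\mathbf Y(u)=u^r\exp\Big(-\sum_{m\ge1}(m-1)!\,\ch_m(E)u^{-m}\Big),\\
\mathbf T(u)=\frac{t(u)-t(u-\epsilon_1)-t(u-\epsilon_2)+t(u-\epsilon_1-\epsilon_2)}{\epsilon_1\epsilon_2}=\partial^2t+\tfrac12K\partial^3t+\cdots.
\end{gather*}
The subsheaves of colength one in $E$ are parametrized by the virtual projective bundle $\mb P(E)$ over $B\times S$. The non-split extensions of a point by $E$ are parametrized by $\mb P(E^\vee[1]\otimes K)$; see \cite{Ne,MMSV}. We insert $\gamma\in H^*(S)$ at the point, and multiply the second correspondence by $(-1)^r$. By the projective bundle formula, the resulting operators have the symbols
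\begin{equation}\label{eq:points}
\begin{aligned}
a_{-1}(\gamma)&=\Res\int_S\gamma\,\mathbf Y(u)^{-1}e^{-\mathbf T(u)},\\
a_1(\gamma)&=-\Res\int_S\gamma\,\mathbf Y(u+K)\,e^{\mathbf T(u)}.
\end{aligned}
\end{equation}

Let $\widehat\ch_m(\gamma)$ be the descendents of $\ch(E)e^{(r-1)K/2}$. Put
\[
\mathfrak d=\widehat\ch_3(1),\qquad a_0(\gamma)=\widehat\ch_1(\gamma),\qquad L_0=-\widehat\ch_2(1)+\tfrac{r^3-r}{24}K^2 .
\]
Following Lehn \cite{Le}, define recursively
\begin{equation}\label{eq:rec}
\begin{aligned}
L_n&=-\tfrac1n[\mathfrak d,a_n(1)]+\tfrac{r|n|}2\,a_n(K)&&(n\ne0),\\
a_{n\pm1}(\gamma)&=-\tfrac1n[L_{\pm1},a_n(\gamma)]&&(\pm n>0).
\end{aligned}
\end{equation}
These operators lower the weight by $rn+O(1)$. So $a(\gamma)(z)=\sum a_n(\gamma)z^{-n-1}$ and $L(z)=\sum L_nz^{-n-2}$ are fields.

The next statement is a form of \cite[Theorem~A(c)]{MMSV}. We include a proof in order to fix the normalization.

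\begin{proposition}\label{prop:vir}
The $L_n$ satisfy the Virasoro relations with central charge $r\chi(S)+(r^3-r)K^2$. Moreover,
\[
[a_m(\gamma),a_n(\gamma')]=-rm\,\delta_{m+n,0}\int_S\gamma\gamma',\qquad [L_m,a_n(\gamma)]=-n\,a_{m+n}(\gamma).
\]
\end{proposition}

\begin{proof}
For $F\in\mb C[K,c_2][\ch_1,\ch_2,\dots][[t_1,t_2,\dots]]$, let $F(\gamma)$ denote the symbol $\int_S\gamma F$, where all variables are $H^*(S)$-valued. In a composition $F_1(\gamma)F_2(\gamma')$, each contraction of a variable $\ch_m$ with a variable $t_m$ inserts the diagonal class $[\Delta]$ of $S\times S$. Since $[\Delta]^j=c_2^{j-1}[\Delta]$, we have
\[
[F_1(\gamma),F_2(\gamma')]=F_3(\gamma\gamma')
\]
for a series $F_3$ independent of $S$. Each relation to be proved thus follows from the vanishing of a universal series.

The same formulas hold equivariantly on $\mb C^2$, where $K=-\epsilon_1-\epsilon_2$, $c_2=\epsilon_1\epsilon_2$ and $\int\gamma=\gamma/c_2$. There they describe the Hecke operators on the moduli spaces of framed sheaves. The $\ch_m$ are algebraically independent functions of the framing parameters and the torus fixed point. Indeed, $\ch_1$ is the sum of the framing parameters, and the other $\ch_m$ are triangular in the power sums of the contents of the boxes. So it suffices to check the relations on the localized equivariant cohomology of these moduli spaces.

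We use \cite[Theorem~14.2.3]{MO}, which in our normalization says the following. There are operators $\alpha^i_n$, $1\le i\le r$, with $[\alpha^i_m,\alpha^j_n]=-mc_2\,\delta_{ij}\delta_{m+n,0}$ and with $\alpha_0^i$ the framing parameters, such that $a_{\pm1}=\sum_i\alpha^i_{\pm1}$, $\ch_2=\frac12\sum_{i,n}\no{\alpha^i_{-n}\alpha^i_n}$ and
\[
\ch_3=\frac16\sum_{i}\sum_{l+m+n=0}\no{\alpha^i_l\alpha^i_m\alpha^i_n}
+K\sum_{n>0}n\Big(\frac12\sum_i\alpha^i_{-n}\alpha^i_n+\sum_{i<j}\alpha^i_{-n}\alpha^j_n\Big).
\]
Passing to $\widehat\ch$ only shifts the $\alpha_0^i$. By induction, \eqref{eq:rec} gives $a_n=\sum_i\alpha_n^i$ and
\[
L_n=-\int\sum_i\Big(\frac12\sum_m\no{\alpha^i_m\alpha^i_{n-m}}+n\rho_iK\alpha^i_n\Big)+\delta_{n,0}\frac{r^3-r}{24}\int K^2,
\]
where $\rho_i=i-\frac{r+1}2$. These are the Feigin--Fuchs operators. Their central charge is $\int(rc_2+12K^2\sum_i\rho_i^2)$, and $12\sum_i\rho_i^2=r^3-r$.
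\end{proof}

\subsection{The action on the spectral cover}

\begin{lemma}\label{lem:a}
Let $\gamma_0$ and $\gamma_2$ be the components of $\gamma$ in $H^0(S)$ and $H^2(S)$. For $n=\pm1$,
\begin{equation}\label{eq:a}
[a_n(\gamma),u_i]=-n\gamma_0z^n,\qquad [a_n(\gamma),X_i^\alpha]=(\gamma_2,\alpha)\,z^nX_i^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Operators in $R$ commute with $u_i$ and $X_i^\alpha$, so we compute modulo $R$. We have $a_{\pm1}(\pt)\equiv0$, and $a_{\pm1}(\gamma)\equiv\Res(Z^{\pm1}J_\gamma)$ for $\gamma\in H^2(S)$. These cases follow from \eqref{eq:ope}.

Let $\gamma=1$. For $\xi,\eta\in R((u))$, let $\mathsf S[\xi,\eta]$ be the operator with symbol
\[
\Res\Big(\tfrac12\xi\,J\cdot J-\eta\big(D_1+\partial^2t^{\pt}+\tfrac12K\cdot\partial^3t^{\dv}\big)\Big),
\]
where $J\cdot J$ is formed with the intersection pairing on $H^2(S)$. Expanding \eqref{eq:points} gives
\[
a_{-1}(1)\equiv\mathsf S[Z^{-1},Z^{-1}],\qquad
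a_1(1)\equiv\mathsf S[-Z,Z]+\Res\Big(Z\frac{Y'}YJ_K+Z'D_K\Big).
\]
The term with $D_1$ varies $T$ by $\eta'_+$, and the term with $t^{\pt}$ varies $\log Y$ by $\eta'_-$. The field $-\frac12\no{J\cdot J}$ is the Sugawara field. The term with $t^{\dv}$ is handled by (R1). Hence $[\mathsf S[\xi,\eta],\log Z]=\eta'$ and
\[
[\mathsf S[\xi,\eta],\Gamma_\alpha]=\Big(-\xi\partial+\tfrac12\alpha^2\xi'+\tfrac12(K\cdot\alpha)(\eta'_--\eta'_+)\Big)\Gamma_\alpha .
\]
Write $h=h(\alpha)$ and $\widetilde\Gamma=\Gamma_\alpha(u_i)(\theta u_i)^h$. We write $\delta$ for the commutator with the operator under consideration.

For $a_{-1}(1)$, put $\xi=Z^{-1}$. Then
\[
\delta Z=-\xi Z',\qquad \delta u_i=z^{-1},\qquad \delta\Gamma_\alpha=-\big(\xi\partial+h\xi'+(K\cdot\alpha)\xi'_+\big)\Gamma_\alpha .
\]
Hence $\delta\widetilde\Gamma=-(K\cdot\alpha)\,\xi'_+(u_i)\widetilde\Gamma$. On the other hand, $\ell'=zZ'/(Z(Z-z))$, so $\delta\ell+z^{-1}\ell'=-\xi'$. Taking non-negative parts gives $\delta\log\kappa_i=-\xi'_+(u_i)$. Thus $\delta X_i^\alpha=0$.

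For $a_1(1)$, using also (R2), we get
\[
\delta Z=ZZ',\qquad \delta u_i=-z,\qquad \delta\Gamma_\alpha=\big(Z\partial+hZ'+(K\cdot\alpha)ZT'\big)\Gamma_\alpha .
\]
Hence $\delta\widetilde\Gamma=(K\cdot\alpha)\,zT'(u_i)\widetilde\Gamma$. Here $\delta\ell-z\ell'=zZ'/Z$, so $\delta\log\kappa_i=zT'(u_i)$. Again $\delta X_i^\alpha=0$.
\end{proof}

\begin{proposition}\label{prop:primary}
Formula \eqref{eq:a} holds for all $n$. With $\wt(\alpha)=h(\alpha)+\frac r2K\cdot\alpha$, we have
\begin{equation}\label{eq:L}
[L_n,p_i]=z^n(\theta+n+1)p_i,\qquad [L_n,X_i^\alpha]=z^n\big(\theta+(n+1)\wt(\alpha)\big)X_i^\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Put $h=h(\alpha)$ and $\widetilde X=z^hX_i^\alpha$. Then \eqref{eq:L} is equivalent to
\begin{equation}\label{eq:Lcyl}
[L_n,u_i]=z^n(\theta+n)u_i,\qquad [L_n,\widetilde X]=z^n\big(\theta+n\,\wt(\alpha)+\tfrac r2K\cdot\alpha\big)\widetilde X .
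\end{equation}
For $n=0$ this follows from $[L_0,\log Z]=-1$ and $[L_0,\Gamma_\alpha]=\frac r2(K\cdot\alpha)\Gamma_\alpha$. Formula \eqref{eq:a} is clear for $n=0$.

Next, $[\mathfrak d,\log Z]=u$ and $[\mathfrak d,\Gamma_\alpha]=-\frac r2(K\cdot\alpha)u\Gamma_\alpha$. Therefore $[\mathfrak d,\ell]=-u\,\theta\ell$. Since $(uf)_+=uf_++\Res f$, we get
\[
[\mathfrak d,\log\kappa]=-u\,\theta\log\kappa+A,\qquad A=\sum_{n>0}z^n\Res Z^{-n}.
\]
The chain rule now gives
\begin{equation}\label{eq:lehn}
\begin{aligned}
[\mathfrak d,u_i]&=-u_i\,\theta u_i,\\
[\mathfrak d,\widetilde X]&=-u_i\,\theta\widetilde X-\Big(h\,\theta u_i+(K\cdot\alpha)\big(\tfrac r2u_i+A\big)\Big)\widetilde X .
\end{aligned}
\end{equation}
By the change of variables $u=u(y)$ in the residue, $A$ is the part of $\sum_j\theta u_j$ with positive powers of $z$.

Suppose that \eqref{eq:a} holds for some $n\ne0$. Then $[a_n(1),A]=-rn\max(n,0)z^n$. The Jacobi identity and \eqref{eq:lehn} give
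\begin{align*}
-\tfrac1n\big[[\mathfrak d,a_n(1)],u_i\big]&=z^n(\theta+n)u_i,\\
-\tfrac1n\big[[\mathfrak d,a_n(1)],\widetilde X\big]&=z^n\Big(\theta+nh+(K\cdot\alpha)\big(\tfrac r2+r\max(n,0)\big)\Big)\widetilde X .
\end{align*}
The term $\frac{r|n|}2a_n(K)$ of $L_n$ adds $-\frac{r|n|}2(K\cdot\alpha)z^n\widetilde X$ to the second line. Since $\max(n,0)-\frac{|n|}2=\frac n2$, we obtain \eqref{eq:Lcyl} for this $n$.

By Lemma \ref{lem:a} this applies to $n=\pm1$. The second formula in \eqref{eq:rec} and the Jacobi identity then carry \eqref{eq:a} from $n$ to $n\pm1$. This completes the induction.
\end{proof}

\section{The proof of the main theorems and the blow-up}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The module structure is given by Proposition \ref{prop:twisted}. By \eqref{eq:ope}, the field of $e_I^{\pm C}$ is, up to a sign independent of $I$,
\[
\prod_{i<j\in I}(u_i-u_j)^{-C^2}\ \no{\prod_{i\in I}\Gamma_{\pm C}(u_i)(\partial_zu_i)^{h(\pm C)}\kappa_i^{\mp K\cdot C}}\ \varepsilon_{\pm kC}.
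\]
We have $\Delta_I^{1-g}=\pm\prod_{i<j\in I}(u_i-u_j)^{-C^2-K\cdot C}$ and $u_i=zp_i(z)$. Proposition \ref{prop:hecke} therefore shows that $\Phi^\pm_{C,k}[f](z)\,\varepsilon_{\pm kC}$ is the field of $\varphi^\pm_{C,k}[f]$, times a sign and an integral power of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) By Propositions \ref{prop:vir} and \ref{prop:primary}, the fields $a(\gamma)(z)$ and $L(z)$ are local with each other and with the fields of $\mc A$. On all generators, $L_{(0)}$ acts as $\partial_z$ and $L_{(1)}$ acts diagonally. So $L$ is a conformal vector.

By \eqref{eq:L}, the element $p_i$ is primary of weight $1$ and $e_i^\alpha$ is primary of weight $\wt(\alpha)$. A product of primary elements with no singular products among them is primary. Adding the weights in either line of \eqref{eq:phi} gives the stated value.

(2) Let $\widetilde{\mathbf H}\subset\mb V$ be spanned by the vectors $\tau(E,\mathfrak z)$, where $E$ is a family of $\mu_H$-stable sheaves with $c_1\in c+\mb Z\mc C$. A modification at a point, or along a curve with $H\cdot C=0$, does not change the slopes of saturated subsheaves. Hence $\widetilde{\mathbf H}$ is preserved by the $Q_k$, by $a_{\pm1}(\gamma)$, by the descendents and by the twists by $\mc O(\pm C)$. It is then preserved by $Q_0^{-1}$ and $Q_r^{-1}$, and so it is a $\widehat{\mc V}(\mc C)$-submodule.

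The stack of stable sheaves is $M(c',n)\times B\mb G_m$. The descendents generate the polynomial ring $R^*(M(c',n))[\ch_1(\pt)]$ in its cohomology, and $\widetilde{\mathbf H}$ is the sum of the graded duals of these rings. Thus $\mathbf H$ is the kernel of $\ch_1(\pt)$ on $\widetilde{\mathbf H}$. None of our symbols contains $t_1^{\pt}$, so all our operators commute with $\ch_1(\pt)$. Hence $\mathbf H$ is a submodule.

If $K\cdot H<0$, or if $S$ is a K3 surface, then the moduli spaces are smooth, and the class of the diagonal is a Chern class of $-\RHom(\mc U,\mc U)$ \cite{Bea,Mk}. This identity holds for all twists of $\mc U$ by line bundles. It is polynomial in the twist, so it also holds for rational twists. Therefore $R^*=H^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
For any curve $C$, the leading term in the operator product of $\varphi^+_{C,r}[f]$ and $\varphi^-_{C,r}[1]$ is $\pm f(p_1,\dots,p_r)$. So $\mc V(\{C\})$ contains all symmetric polynomials in the $p_i$.

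(1) Here $(C,C)=1$ and $K\cdot C=-1$. Let $l_{ij}$ be the coefficient of $x^j$ in the Lagrange polynomial $\prod_{m\ne i}(x-p_m)/(p_i-p_m)$. Put
\[
\psi_j=\sum_ip_i^{\,j}e_i^C,\qquad \psi_j^*=\varepsilon(C,C)\sum_il_{ij}\,e_i^{-C}.
\]
Then $\psi_j=\varphi^+_{C,1}[p^j]$, and $\psi^*_j$ is a combination of the $\varphi^-_{C,1}[p^m]$ whose coefficients are symmetric polynomials. Since $\sum_ip_i^{\,j}l_{ij'}=\delta_{jj'}$, we have
\[
\psi_j(z)\psi^*_{j'}(w)\sim\frac{\delta_{jj'}}{z-w},
\]
and the other operator products are regular. The weights follow from $\wt(C)=1-\frac r2$, $\wt(-C)=\frac r2$ and $\deg l_{ij}=-j$.

Let $L^F$ be the conformal vector of the fermions for which they are primary of these weights. Its central charge is
\[
\sum_{j=0}^{r-1}\Big(1-12\big(j-\tfrac{r-1}2\big)^2\Big)=r-(r^3-r).
\]
The difference $L-L^F$ commutes with the fermions. It is therefore a Virasoro vector, of central charge $r(\chi(S)-1)+(r^3-r)(K^2+1)$. Finally, every vector of $\mathbf H$ is killed by all sufficiently high modes of $\psi_j$ and $\psi_j^*$. Any such Clifford module is the Fock space tensored with its space of vacuum vectors.

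(2) Here $K\cdot C=0$, so $\varphi^\pm_{C,1}[1]=\sum_ie_i^{\pm C}$. These are the diagonal Chevalley currents in $r$ copies of the level one lattice construction.

(3) Since $(C,C)=0$, the elements $e_i^{\pm C}$ are even and commute. Put
\[
x_i=e_i^C\prod_{j\ne i}(p_i-p_j)^{1-g}.
\]
As $K\cdot C=2g-2$, formula \eqref{eq:phi} becomes, up to sign,
\[
\varphi^\pm_{C,k}[f]=\sum_{|I|=k}f(p_I)\prod_{i\in I,\ j\notin I}(p_i-p_j)^{g-1}\prod_{i\in I}x_i^{\pm1}.
\]
These are the abelianized dressed minuscule monopole operators of $(\mathrm{GL}_r,\mathfrak{gl}_r^{\oplus g})$. Together with the symmetric polynomials in the $p_i$, they generate the coordinate ring of the Coulomb branch; see \cite[\S6]{BFN} and \cite[Proposition~3.1]{We}.
\end{proof}

\begin{thebibliography}{MMSV}
\bibitem[ACF]{ACF} T. Arakawa, T. Creutzig, B. Feigin, \emph{Urod algebras and translation of W-algebras}, arXiv:2010.02427.
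\bibitem[Bak]{Bak} B. Bakalov, \emph{Twisted logarithmic modules of vertex algebras}, Comm. Math. Phys. 345 (2016).
\bibitem[Bar]{Bar} V. Baranovsky, \emph{Moduli of sheaves on surfaces and action of the oscillator algebra}, J. Differential Geom. 55 (2000).
\bibitem[BDM]{BDM} K. Barron, C. Dong, G. Mason, \emph{Twisted sectors for tensor product vertex operator algebras associated to permutation groups}, Comm. Math. Phys. 227 (2002).
\bibitem[Bea]{Bea} A. Beauville, \emph{Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels}, Geometry and Analysis (Bombay, 1992), Tata Inst. Fund. Res., 1995.
\bibitem[BFL]{BFL} M. Bershtein, B. Feigin, A. Litvinov, \emph{Coupling of two conformal field theories and Nakajima--Yoshioka blow-up equations}, arXiv:1310.7281.
\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
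\bibitem[Bu]{Bu} D. Butson, \emph{Vertex algebras from divisors on Calabi--Yau threefolds}, arXiv:2312.03648.
\bibitem[BR]{BR} D. Butson, M. Rap\v{c}\'ak, \emph{Perverse coherent extensions on Calabi--Yau threefolds and representations of cohomological Hall algebras}, arXiv:2309.16582.
\bibitem[DPSSV]{DPSSV} D.-E. Diaconescu, M. Porta, F. Sala, O. Schiffmann, E. Vasserot, \emph{Cohomological Hall algebras of one-dimensional sheaves on surfaces and Yangians}, arXiv:2603.03386.
\bibitem[DHSV]{DHSV} R. Dijkgraaf, L. Hollands, P. Su{\l}kowski, C. Vafa, \emph{Supersymmetric gauge theories, intersecting branes and free fermions}, JHEP 02 (2008).
\bibitem[FG]{FG} B. Feigin, S. Gukov, \emph{$\mathrm{VOA}[M_4]$}, arXiv:1806.02470.
\bibitem[GP]{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem[Gr]{Gr} I. Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. 3 (1996).
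\bibitem[He]{He} J. Heinloth, \emph{Cohomology of the moduli stack of coherent sheaves on a curve}, Geometry and Arithmetic, EMS, 2012.
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[JLZ]{JLZ} Q. Jiang, W.-P. Li, Y. Zhao, \emph{Instantons on the blown-up surface and the affine vertex algebra}, arXiv:2511.18959.
\bibitem[JZ]{JZ} Q. Jiang, S. Zong, \emph{Flag correspondences between derived Grassmannians: Clifford relations and flops}, arXiv:2611.38859.
\bibitem[Jo]{Jo} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.
\bibitem[Kac]{Kac} V. Kac, \emph{Vertex algebras for beginners}, 2nd ed., Amer. Math. Soc., 1998.
\bibitem[Le]{Le} M. Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. 136 (1999).
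\bibitem[Li]{Li} H. Li, \emph{Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules}, Contemp. Math. 193 (1996).
\bibitem[MaO]{MaO} A. Marian, D. Oprea, \emph{Virtual intersections on the Quot scheme and Vafa--Intriligator formulas}, Duke Math. J. 136 (2007).
\bibitem[Mk]{Mk} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).
\bibitem[MO]{MO} D. Maulik, A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
\bibitem[MMSV]{MMSV} A. Mellit, A. Minets, O. Schiffmann, E. Vasserot, \emph{Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$-algebras}, arXiv:2311.13415.
\bibitem[Na1]{Na1} H. Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994).
\bibitem[Na2]{Na2} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.
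\bibitem[Na3]{Na3} H. Nakajima, \emph{Convolution on homology groups of moduli spaces of sheaves on K3 surfaces}, Contemp. Math. 322 (2003).
\bibitem[Ne]{Ne} A. Negu\c{t}, \emph{Hecke correspondences for smooth moduli spaces of sheaves}, Publ. Math. IH\'ES 135 (2022).
\bibitem[SV]{SV} O. Schiffmann, E. Vasserot, \emph{Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ. Math. IH\'ES 118 (2013).
\bibitem[VW]{VW} C. Vafa, E. Witten, \emph{A strong coupling test of S-duality}, Nuclear Phys. B 431 (1994).
\bibitem[We]{We} A. Weekes, \emph{Generators for Coulomb branches of quiver gauge theories}, arXiv:1903.07734.
\end{thebibliography}

\end{document}
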